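\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\pv}{p.v.}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Bernstein problem for nonlocal minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire solutions of the nonlocal minimal graph equation of order $s\in(0,1)$. We first solve Dirichlet problems in balls with the help of an explicit barrier, and deduce that the Simons cone minimizes the fractional perimeter in all sufficiently high even dimensions. We then construct smooth entire solutions that are not affine. Thus the nonlocal Bernstein problem has a negative answer in high dimensions. Both results hold for every $s\in(0,1)$, and the bound on the dimension does not depend on $s$.
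\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the nonlocal minimal graph equation
\begin{equation}\label{eq}
\pv\int_{\R^n}G_n\left(\frac{u(y)-u(x)}{\abs{y-x}}\right)\frac{dy}{\abs{y-x}^{n+s}}=0,
\qquad G_n(t)=\int_0^t\frac{d\tau}{(1+\tau^2)^{(n+1+s)/2}},
\end{equation}
where $s\in(0,1)$. The nonlocal Bernstein problem asks whether a solution defined in the whole of $\R^n$ must be affine.

The equation comes from the fractional perimeter of Caffarelli, Roquejoffre, and Savin \cite{CRS}. In $\R^N$ we write $K(Y)=\abs{Y}^{-N-s}$ and $L(A,B)=\int_A\int_BK(X-Y)\,dY\,dX$. The $s$-perimeter of $E$ in a bounded open set $\Omega$ is
\[
\Per_s(E;\Omega)=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E).
\]
The set $E$ is \emph{$s$-minimal in $\Omega$} if this quantity is finite and least among all sets that agree with $E$ outside $\Omega$. It is \emph{$s$-minimal in $\R^N$} if it is $s$-minimal in every ball. If $\p E$ is smooth near $X\in\p E$, its nonlocal mean curvature is
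\begin{equation}\label{Hdef}
H_E(X)=\pv\int_{\R^N}(\chi_E-\chi_{E^c})(Y)\,K(X-Y)\,dY.
\end{equation}
With this sign, balls have negative curvature. The curvature vanishes at smooth boundary points of $s$-minimal sets, and for the subgraph
\[
E_u=\{(x,t)\in\R^n\times\R\colon t<u(x)\}
\]
the condition $H_{E_u}=0$ is \eqref{eq}.

For the classical area functional, Bombieri, De Giorgi, and Giusti \cite{BDG} proved that the Simons cone in $\R^8$ is minimizing, and constructed non-affine entire minimal graphs over $\R^8$. In the nonlocal case, Figalli and Valdinoci \cite{FV} showed that entire $s$-minimal graphs over $\R^n$ are flat whenever $\R^n$ contains no singular $s$-minimal cone. By \cite{SV} this applies if $n\le2$, and by \cite{CV} it applies if $n\le7$ and $s$ is close to $1$. Flatness holds in all dimensions under additional bounds on the gradient or on the growth; see \cite{FaV} and \cite{CFL}. In the opposite direction, D\'avila, del Pino, and Wei \cite{DPW} found stable cones in $\R^7$ for small $s$, and Felipe-Navarro and Sanz-Perela \cite{FS1} proved that the Simons cone is stable in even dimensions $n\ge14$. Stability is weaker than minimality. To our knowledge, neither a singular $s$-minimal cone nor a non-affine entire solution of \eqref{eq} has been found, for any $s$ or $n$.

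We write points of $\R^{2m}$ as $x=(x',x'')\in\R^m\times\R^m$ and set
\[
q(x)=x'\cdot x'',\qquad \cC=\{x\in\R^{2m}\colon q(x)>0\}.
\]
Since $4q(x)=\abs{x'+x''}^2-\abs{x'-x''}^2$, the boundary of $\cC$ is the Simons cone. Our main result is the following.

\begin{thm}\label{ThmMain}
There is an absolute constant $m_0$ with the following property. For every $m\ge m_0$ and every $s\in(0,1)$ there exists a non-affine function $u\in C^\infty(\R^{2m})$ whose subgraph is $s$-minimal in $\R^{2m+1}$. In particular, $u$ solves \eqref{eq} in $\R^{2m}$. The function $u$ depends only on $\abs{x}$ and $q(x)$, is odd in $q$, and is non-negative in $\cC$.
\end{thm}

On the way we obtain, with the same $m_0$:

\begin{thm}\label{ThmCone}
For every $m\ge m_0$ and every $s\in(0,1)$, the cone $\cC$ is $s$-minimal in $\R^{2m}$.
\end{thm}

The product of an $s$-minimal set with a line is $s$-minimal. Hence we have:

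\begin{cor}
Let $n\ge 2m_0$ and $s\in(0,1)$. Then \eqref{eq} has a smooth non-affine solution in $\R^n$, and there is an $s$-minimal set in $\R^n$ whose boundary has a singular set of dimension $n-2m_0$.
\end{cor}

We do not compute $m_0$. The smallest dimension in which these conclusions hold is not determined here.

Our approach is related to the treatment of the asymptotic Dirichlet problem for $f$-minimal graphs by Casteras, Heinonen, and Holopainen \cite{CHH}. Their barrier, which follows \cite{HV}, combines an angular function with a negative power of the distance to a point. The mean curvature of geodesic spheres gives this power a sign that absorbs all other terms. A nonlinear term of the equation is frozen and only its size is used, and an entire solution is obtained from solutions in balls. We follow them in using a barrier and solutions in balls, and our barrier and freezing step resemble theirs, with large dimension in the role of negative curvature. Our barrier is the set
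\begin{equation}\label{intro-barrier}
\left\{(x,t)\colon \frac{x'}{\abs{x'}}\cdot x''-t\,\abs{x'}^{-3/2}>0\right\}.
\end{equation}
Its slices $\{x'=\text{const}\}$ are half-spaces, and therefore its curvature is an integral over $\R^m$. After freezing the nonlinearity, this integral becomes a linear expression in second differences. The negative power makes the second differences positive outside a set of directions of exponentially small measure.

Let us explain what replaces the uniform height estimate of \cite{CHH}. The set \eqref{intro-barrier} bounds solutions only from below in $\cC$, and we have no upper barrier. We therefore normalize the solutions by rescaling, in the spirit of Simon \cite{Simon}. The limit could then be equal to $+\infty$ on a set $P$. We show that $P$ would contain $\{q>M\}$ for some $M$, and we exclude this by touching the limit with a perturbation of \eqref{intro-barrier}.

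Some other ideas are borrowed as well. Subsolutions given by the quadratic form times a power go back to \cite{BDG}; see also \cite{DP}. Convexity of the kernel in the squared distance was used for functions odd with respect to the Simons cone in \cite{FS2}. The two touching arguments in Subsection~\ref{subsec-P} are modelled on the nonlocal Harnack inequality of Caffarelli and Silvestre \cite{CS}.

The curvature computations are collected in Section~\ref{sec-curv}. In Section~\ref{sec-balls} we estimate the solutions in balls from below and prove Theorem~\ref{ThmCone}. Section~\ref{sec-entire} contains the height estimate and the proof of Theorem~\ref{ThmMain}.

\section{Curvature estimates}\label{sec-curv}

From now on $n=2m$ with $m\ge10$, and $e$ is the first basis vector of $\R^m$. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on $m$ and $s$ unless they are called absolute.

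\subsection{Symmetries}
The group $O(m)\times O(m)$ acts on $\R^n$ by rotating $x'+x''$ and $x'-x''$ separately. Its orbits are the joint level sets of $\abs{x}$ and $q(x)$, and \emph{invariant} will refer to this action. We call a point \emph{normal} if it has the form
\[
x=(re,ze),\qquad r>0,\quad 0\le z\le r.
\]
The orbit of any $x\in\bar\cC\setminus\{0\}$ contains a normal point, with
\[
r=r(x)=\tfrac12\bigl(\abs{x'+x''}+\abs{x'-x''}\bigr),\qquad z=q(x)/r(x).
\]

For $\abs{\eta}\le1/10$, let $\alpha\in(-\pi/4,\pi/4)$ satisfy $\sin2\alpha=2\eta$, and put
\[
\nu=\cos2\alpha,\qquad \beta=2\eta/\nu,\qquad q_\eta(y)=q(y)-\eta\abs{y}^2.
\]
In the orthonormal coordinates $\xi=y'\cos\alpha-y''\sin\alpha$, $\zeta=y'\sin\alpha+y''\cos\alpha$ we have
\begin{equation}\label{rot}
q_\eta=\nu\,\xi\cdot\zeta-2\eta\abs{\xi}^2,\qquad
\abs{\xi}^2=\abs{y'}^2\cos^2\alpha+\abs{y''}^2\sin^2\alpha-2\eta\,q(y).
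\end{equation}
We define
\[
w_\eta(y)=\abs{\xi}^{1/2}q_\eta(y).
\]
Thus \eqref{intro-barrier} is the subgraph of $w_0$. The vector $\xi$ is a linear combination of $y'+y''$ and $y'-y''$ with positive coefficients. Consequently,
\begin{equation}\label{orbit}
\text{on each orbit in }\bar\cC\setminus\{0\},\ \abs{\xi}\text{ is largest at the normal point.}
\end{equation}

Let $x$ be a normal point with $q_\eta(x)\ge0$. By \eqref{rot}, its coordinates are
\begin{equation}\label{xcoord}
\xi=\rho e,\qquad \zeta=(\mu+\beta)\rho e,\qquad\text{where }\ \mu=\frac{q_\eta(x)}{\nu\rho^2}.
\end{equation}
Here $\rho=r\cos\alpha-z\sin\alpha\ge r\sqrt{1-2\abs\eta}$, so $\frac25\abs{x}^2\le\rho^2\le\abs{x}^2$. Since $q_\eta(x)\le\frac35\abs{x}^2$, we get
\begin{equation}\label{mubounds}
\frac{q_\eta(x)}{\abs{x}^2}\le\mu\le\frac{3q_\eta(x)}{\abs{x}^2}\le2,\qquad \abs\beta\le3\abs\eta\le1.
\end{equation}

\subsection{Sets ruled by half-spaces}
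Let $F\subset\R^m\times\R^k$ be a set whose slice over each $\xi\ne0$ is a half-space of $\R^k$. Suppose that $\p F$ is smooth near a point $X=(\rho e,Z)\in\p F$. Let $\rho\,d(y)$ be the signed distance from $Z$ to the boundary of the slice over $\rho y$, positive when $Z$ is in the slice.

We write \eqref{Hdef} as an absolutely convergent integral by pairing $X+Y$ with $X-Y$, and integrate over the slices. For a half-space $S\subset\R^k$ with signed distance $a$ from $Z$, and for $\ell>0$, we have
\[
\int_{\R^k}\frac{(\chi_S-\chi_{S^c})(W)\,dW}{(\ell^2+\abs{W-Z}^2)^{(m+k+s)/2}}
=c\int_0^{a}\frac{dv}{(\ell^2+v^2)^{(m+1+s)/2}}=\frac{c\,G_m(a/\ell)}{\ell^{m+s}}.
\]
Therefore
\[
H_F(X)=c\rho^{-s}\int_{\R^m}\left[G_m\left(\frac{d(e+h)}{\abs h}\right)+G_m\left(\frac{d(e-h)}{\abs h}\right)\right]\frac{dh}{\abs{h}^{m+s}}.
\]
Now we freeze the nonlinearity. For a function $f$ with $f(e)=0$, write
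\[
\delta f(h)=f(e+h)+f(e-h).
\]
Since $G_m$ is odd, the previous formula becomes
\begin{equation}\label{frozen}
H_F(X)=c\rho^{-s}\int_{\R^m}\vartheta(h)\,\delta d(h)\,\frac{dh}{\abs{h}^{m+1+s}},
\end{equation}
where
\[
\vartheta(h)=\int_0^1G_m'\left(\frac{\theta\,d(e+h)-(1-\theta)\,d(e-h)}{\abs h}\right)d\theta .
\]
We use only two properties of this coefficient:
\begin{equation}\label{theta}
0<\vartheta\le1,\qquad\text{and}\qquad \vartheta(h)\ge e^{-m\sigma^2}\ \text{ if }\ \abs{d(e\pm h)}\le\sigma\abs h.
\end{equation}

\subsection{Construction of a barrier}
Let $\Lambda>0$ and $b\in\R$, and let $F$ be the subgraph of $\Lambda w_\eta-b$. By \eqref{rot},
\[
F=\left\{(\xi,\zeta,\tau)\colon \frac{\xi}{\abs\xi}\cdot\zeta-\kappa\abs{\xi}^{-3/2}(\tau+b)-\beta\abs\xi>0\right\},\qquad\kappa=\frac1{\Lambda\nu},
\]
up to a null set. Let $X=(x,t)\in\p F$, where $x$ is normal and $q_\eta(x)\ge0$. Then $\kappa\rho^{-3/2}(t+b)=\mu\rho$ by \eqref{xcoord}. Set
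\[
\lambda=\frac{\kappa^2\rho^{-3}}{1+\kappa^2\rho^{-3}}\in(0,1),\qquad A(p)=\bigl((1-\lambda)p+\lambda p^{-1/2}\bigr)^{-1/2}.
\]
Computing the distance to the boundary of a slice, we find that
\begin{equation}\label{dbarrier}
d=\mu\sqrt{1-\lambda}\,\phi-\beta\psi,
\end{equation}
where
\[
\phi(y)=A(\abs y^2)\bigl(y_1-\abs{y}^{-1/2}\bigr),\qquad
\psi(y)=\sqrt{1-\lambda}\,A(\abs y^2)\bigl(\abs y^2-y_1\bigr).
\]
Uniformly in $\lambda\in[0,1)$, we have
\begin{equation}\label{Abounds}
A(1)=1,\qquad -\tfrac12\le\frac{pA'(p)}{A(p)}\le\tfrac14,\qquad p^2\abs{A''(p)}\le A(p).
\end{equation}
In particular, $p^{-1/2}\le A(p)\le p^{1/4}$ for $p\ge1$. The function $\psi$ has bounded second derivatives near $e$, and $\abs{\psi(y)}\le1+\abs y$. Hence
\begin{equation}\label{psiest}
\int_{\R^m}\abs{\delta\psi(h)}\,\frac{dh}{\abs{h}^{m+1+s}}\le C,
\end{equation}
with $C$ independent of $\lambda\in[0,1)$.

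To estimate $\delta\phi$, we write $\ell=\abs h$, $a=\abs{h_1}/\ell$, and $p=1+\ell^2$, and we assume that $a<1$. With $\Phi(p)=A(p)(1-p^{-1/4})$ we have
\[
\delta\phi(h)=\Phi(p+2h_1)+\Phi(p-2h_1)+h_1\bigl(A(p+2h_1)-A(p-2h_1)\bigr).
\]
Note that $2\abs{h_1}\le ap$ and $p\ge1$. By \eqref{Abounds}, both $\abs{\Phi''}$ and $\abs{A'}$ are at most an absolute multiple of $(1-a)^{-3}A(p)/p$ on the interval $[(1-a)p,(1+a)p]$. So Taylor's formula gives
\[
\abs{\delta\phi(h)-2\Phi(p)}\le\frac{C_0a^2}{(1-a)^3}\,\frac{\ell^2A(p)}{p}
\]
with an absolute constant $C_0$. Since $1-p^{-1/4}\ge\frac14(1-p^{-1})=\ell^2/(4p)$, it follows that
\begin{equation}\label{key}
\delta\phi(h)\ge\left(\frac12-\frac{C_0a^2}{(1-a)^3}\right)\frac{\ell^2A(p)}{p}.
\end{equation}
We fix an absolute constant $a_0\in(0,1/2)$ such that the bracket is at least $1/4$ for $a\le a_0$, and we assume that $m^{-1/2}\le a_0$.

With respect to the uniform probability measure on the unit sphere of $\R^m$, the variable $a\in[0,1]$ has the density $c_m(1-a^2)^{(m-3)/2}$, where $c_m/\sqrt m$ lies between two positive absolute constants. Let $\omega$ be the area of this sphere. Until the next lemma all constants are absolute.

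The directions with $a>a_0$ may give a negative contribution. We have
\[
\int_0^\infty\frac{\ell^2A(p)}{p}\,\frac{d\ell}{\ell^{2+s}}\le\int_0^\infty\frac{\ell^{-s}\,d\ell}{(1+\ell^2)^{3/4}}\le\frac3{1-s},
\]
and $(1-a)^{-3}\le8(1-a^2)^{-3}$. Therefore \eqref{key} and $0<\vartheta\le1$ imply that
\begin{equation}\label{loss}
\frac1\omega\int_{\{a>a_0\}}\vartheta\,\delta\phi\,\frac{dh}{\abs h^{m+1+s}}\ge-\frac{C\sqrt m\,(1-a_0^2)^{(m-9)/2}}{1-s}.
\end{equation}

In the remaining directions $\delta\phi\ge0$, and we keep only the set
\[
S=\{h\colon \ell\le m^{-1/2},\ a\le m^{-1/2}\}.
\]
By \eqref{mubounds} and \eqref{dbarrier},
\[
\abs{d(e\pm h)}\le C(\abs{h_1}+\abs h^2)\le2Cm^{-1/2}\abs h\quad\text{for }h\in S.
\]
Thus $\vartheta\ge c$ in $S$ by \eqref{theta}. Moreover, $\delta\phi\ge\ell^2/12$ in $S$, and the event $a\le m^{-1/2}$ has probability at least $c$. Hence
\begin{equation}\label{gain}
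\frac1\omega\int_{\{a\le a_0\}}\vartheta\,\delta\phi\,\frac{dh}{\abs h^{m+1+s}}\ge c\int_0^{m^{-1/2}}\ell^{-s}\,d\ell\ge\frac{c\,m^{-1/2}}{1-s}.
\end{equation}
The sum of \eqref{loss} and \eqref{gain} is positive as soon as $m$ exceeds an absolute constant. In view of \eqref{frozen}, \eqref{dbarrier}, and \eqref{psiest}, we have established the following.

\begin{lem}\label{barrier}
There is an absolute constant $m_0\ge10$ such that the following holds for $m\ge m_0$ and $s\in(0,1)$. Let $\Lambda>0$, $b\in\R$, and $\abs\eta\le1/10$, and let $v=\Lambda w_\eta-b$. If $x$ is a normal point with $q_\eta(x)\ge0$, then
\[
H_{E_v}\bigl(x,v(x)\bigr)\ge-C\abs\eta\,\abs{x}^{-s},
\]
where $C$ depends only on $m$ and $s$.
\end{lem}

We assume that $m\ge m_0$ in the rest of the paper.

\subsection{Quadrics}
The same formula applies to the level sets of $q_\eta$ in $\R^n$.

\begin{lem}\label{quadric}
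Let $\abs\eta\le1/10$, let $x$ be a normal point with $q_\eta(x)\ge0$, and let $F=\{y\in\R^n\colon q_\eta(y)>q_\eta(x)\}$. Then
\[
-C\left(\frac{q_\eta(x)}{\abs x^2}+\abs\eta\right)\le\abs{x}^sH_F(x)\le-c\,\frac{q_\eta(x)}{\abs x^2}+C\abs\eta.
\]
\end{lem}

\begin{proof}
By \eqref{rot} and \eqref{xcoord}, formula \eqref{frozen} holds with $d=\mu f-\beta\psi$, where $f(y)=(y_1-1)/\abs y$ and $\psi$ corresponds to $\lambda=0$. The function
\[
\delta f(h)=h_1\left(\frac1{\abs{e+h}}-\frac1{\abs{e-h}}\right)
\]
is negative for $h_1\ne0$ and integrable against $\abs h^{-m-1-s}$. By \eqref{mubounds} and \eqref{theta}, we have $\vartheta\ge c$ for $\abs h\le1/2$. Both inequalities now follow from \eqref{mubounds} and \eqref{psiest}.
\end{proof}

We also need two volume estimates. For $y'\ne0$, the set $\{y''\colon0<y'\cdot y''\le b\}$ is a slab of width $b/\abs{y'}$. Integrating over $y'$, we obtain
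\begin{equation}\label{slab1}
\abs{\{0<q\le b\}\cap B_R}\le CbR^{n-2}.
\end{equation}
If $x=(re,ze)$ is normal and $\ell\ge4z$, then $B_\ell(x)$ contains all points with $\abs{y'-re}<\ell/4$ and $\abs{y''}<\ell/2$. Therefore
\begin{equation}\label{slab2}
\abs{\{0<q<b\}\cap B_\ell(x)}\ge c\,\ell^{n-1}\min\left\{\ell,\frac b{r+\ell}\right\}.
\end{equation}

\section{Existence of $s$-minimal graphs in balls}\label{sec-balls}

\subsection{Known results}
We identify sets that differ by a null set. Boundaries and interiors of $s$-minimal sets are understood in the measure-theoretic sense. We say that $E$ is a \emph{supersolution near} $X$ if $L(A,E)\le L(A,(E\cup A)^c)$ for all sets $A\subset E^c$ contained in a fixed ball centered at $X$. This holds when adding any such $A$ to $E$ is an admissible variation of a minimizer. We use the following facts.

\begin{enumerate}
\item[(F1)] Suppose that $E_j$ is $s$-minimal in $B_{R_j}\subset\R^N$, with $R_j\to\infty$. Then a subsequence converges in $L^1_{\rm loc}$, and every limit is $s$-minimal in $\R^N$ \cite[Section 3]{CRS}. A set $P$ is $s$-minimal in $\R^N$ if and only if $P\times\R$ is $s$-minimal in $\R^{N+1}$ \cite[Section 10]{CRS}.

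\item[(F2)] If $E$ is $s$-minimal in $B_R(X)\subset\R^N$ and $X$ is not an interior point of $E^c$, then $\abs{E\cap B_R(X)}\ge cR^N$ \cite[Theorem 4.1]{CRS}. The same holds with $E$ and $E^c$ interchanged. In particular, $E$ agrees with its interior up to a null set.

\item[(F3)] Let $E$ be a supersolution near $X\in\p E$. Suppose that $X\in\p F$, that $\p F$ is smooth near $X$, and that $F\subset E$ near $X$. Then $(\chi_E-\chi_F)K(X-\cdot)$ is integrable, and
\[
H_F(X)+2\int(\chi_E-\chi_F)(Y)\,K(X-Y)\,dY\le0.
\]
This is \cite[Theorem 5.1]{CRS} combined with monotone convergence near $X$.

\item[(F4)] Let $B\subset\R^n$ be a ball and $g\in C(\R^n)$. There is a unique set that agrees with $E_g$ outside $B\times\R$ and is $s$-minimal in $B\times(-T,T)$ for every $T$. It is the subgraph of a function that is uniformly continuous in $B$. See \cite{Lom} for existence, \cite{CL} for uniqueness, and \cite[Theorem 1.1]{DSV} for the last statement.

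\item[(F5)] If $u\colon\R^n\to\R$ is measurable and bounded in $B_{2R}$, and $E_u$ is $s$-minimal in $B_{2R}\times(-T,T)$ for every $T$, then $u\in C^\infty(B_R)$. This follows from the interior gradient estimate of Cabr\'e and Cozzi \cite[Theorem 1.1]{CC}.
\end{enumerate}

\subsection{A comparison lemma}
We call a measurable function $u\colon\R^n\to[-\infty,\infty]$ \emph{symmetric} if it depends only on $\abs x$ and $q(x)$ and is odd in $q$. Such a function cannot lie above our barrier on both sides of the cone, so we need to compare the two sides.

For $y'\ne0$, we write $y''=p\,y'/\abs{y'}+y^\perp$ with $y^\perp\cdot y'=0$, and define
\[
y^\sharp=\bigl(y',\,-p\,y'/\abs{y'}+y^\perp\bigr),\qquad
y^\flat=\bigl(-y',\,-p\,y'/\abs{y'}+y^\perp\bigr).
\]
These maps are commuting measure-preserving involutions that preserve $\abs{y'}$ and $\abs{y''}$. Moreover, $q(y^\sharp)=-q(y)$ and $q(y^\flat)=q(y)$.

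\begin{lem}\label{kernel}
Let $x\in\cC$ be normal. If $D\subset\cC\times\R$ is measurable and invariant under $(y,\sigma)\mapsto(y^\flat,\sigma)$, then
\[
\int_DK(x-y^\sharp,\sigma)\,dy\,d\sigma\le\int_DK(x-y,\sigma)\,dy\,d\sigma,
\]
and the left side is finite.
\end{lem}

\begin{proof}
The left side is finite because $y^\sharp\notin\cC$ stays away from $x$. Let $x=(re,ze)$ and $y\in\cC$, so that $p>0$. Put $a_1=r\,e\cdot y'$, $a_2=zp\,e\cdot y'/\abs{y'}$, and $a_3=z\,e\cdot y^\perp$. The scalar products of $x$ with $y$ and $y^\flat$ are $a_3\pm(a_1+a_2)$. Those with $y^\sharp$ and $(y^\flat)^\sharp$ are $a_3\pm(a_1-a_2)$. The four points have the same norm, and $\abs{a_1-a_2}\le\abs{a_1+a_2}$ since $a_1a_2\ge0$. As $K(x-y,\sigma)$ is a convex function of $\abs{x-y}^2$, we get
\[
K(x-y^\sharp,\sigma)+K\bigl(x-(y^\flat)^\sharp,\sigma\bigr)\le K(x-y,\sigma)+K(x-y^\flat,\sigma).
\]
Integration over $D$ gives the claim.
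\end{proof}

\begin{lem}\label{comparison}
Let $u$ be symmetric, with $u\ge0$ in $\cC$. Let $v\in C(\R^n)$ depend only on $\abs{y'}$, $\abs{y''}$, and $q(y)$, and write $v^+=\max\{v,0\}$. Suppose that, for some $b>0$,
\[
v(y)\le u(y)\quad\text{and}\quad -v(y^\sharp)\ge v^+(y)+b\qquad\text{for a.e. }y\in\cC.
\]
Let $x\in\cC$ be a normal point near which $v$ is smooth, and suppose that $t=v(x)\ge0$. If $X=(x,t)\in\p E_u$ and $E_u$ is a supersolution near $X$, then
\[
H_{E_v}(X)+2\int_\cC\int_{v^+(y)}^{v^+(y)+b}K(x-y^\sharp,t+\tau)\,d\tau\,dy\le0.
\]
\end{lem}

\begin{proof}
Let $f=\chi_{E_u}-\chi_{E_v}$, and define the following subsets of $\cC\times\R$:
\[
D=\{v^+(y)<\tau<u(y)\},\qquad D'=\{v^+(y)<\tau<v^+(y)+b\}.
\]
For a.e. $(y,\tau)\in\cC\times\R$ we have $f(y,\tau)\ge\chi_D(y,\tau)$. Since $u$ is symmetric and $u\ge v^+$ in $\cC$, we also have
\[
f(y^\sharp,-\tau)=\chi_{\{\tau>u(y)\}}-\chi_{\{\tau>-v(y^\sharp)\}}\ge\chi_{D'}(y,\tau)-\chi_D(y,\tau).
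\]
Hence
\begin{align*}
\int f(Y)K(X-Y)\,dY&\ge\int_D\bigl[K(x-y,t-\tau)-K(x-y^\sharp,t+\tau)\bigr]\,dy\,d\tau\\
&\quad+\int_{D'}K(x-y^\sharp,t+\tau)\,dy\,d\tau.
\end{align*}
In $D$ both $t$ and $\tau$ are non-negative, and so $K(x-y^\sharp,t+\tau)\le K(x-y^\sharp,t-\tau)$. Thus the integral over $D$ is non-negative by Lemma~\ref{kernel}, and the claim follows from (F3).
\end{proof}

\subsection{Proof of Theorem \ref{ThmCone}}
We use the exterior data
\[
g(x)=r(x)^{1/2}q(x).
\]
This function is continuous, symmetric, and homogeneous of degree $5/2$. By \eqref{orbit}, we have $w_0\le g$ in $\cC$, with equality at normal points. For integers $k\ge3$, let $u_k$ be the function given by (F4) for the ball $B_k$ and the data $g$. By uniqueness, $E_{u_k}$ is invariant, and the isometry $(x',x'',t)\mapsto(x',-x'',-t)$ maps it onto its complement. Hence $u_k$ is symmetric.

\begin{lem}\label{lower}
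We have $u_k\ge g$ in $\cC$.
\end{lem}

\begin{proof}
Write $u=u_k$, and let $\bar u$ be the continuous extension of $u|B_k$ to $\bar B_k$. It vanishes on $\p\cC\cap\bar B_k$, but it need not agree with $g$ on $\p B_k$. If $x\in\bar B_k$ and $\bar u(x)<g(x)$, then $X=(x,\bar u(x))\in\p E_u$, and the part of $E_u^c$ near $X$ lies in $B_k\times\R$. Thus $E_u$ is a supersolution near $X$, even if $x\in\p B_k$.

We first show that $u\ge0$ in $\cC$. Otherwise $\bar u$ attains a negative minimum $-b$ over $\bar\cC\cap\bar B_k$ at a point $x\in\cC$, which we may take to be normal. We apply (F3) at $(x,-b)$ to the half-space $F=\{\tau<-b\}$, for which $H_F=0$. This gives
\[
\int_\cC\left[\int_0^{b+u(y)}K(x-y,\sigma)\,d\sigma+\int_0^{b-u(y)}K(x-y^\sharp,\sigma)\,d\sigma\right]dy\le0.
\]
The kernel is even in $\sigma$, and $b-u>-(b+u)$. Hence the left side is strictly larger than
\[
\int_\cC\int_0^{b+u(y)}\bigl[K(x-y,\sigma)-K(x-y^\sharp,\sigma)\bigr]\,d\sigma\,dy.
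\]
This is non-negative by Lemma~\ref{kernel}, and we have a contradiction.

Suppose next that $g-\bar u$ has a positive maximum $b$ over $\bar\cC\cap\bar B_k$. Again it is attained at a normal point $x\in\cC$. The function $v=w_0-b$ satisfies $v\le g-b\le u$ in $\cC$ and $v(x)=\bar u(x)\ge0$. Furthermore,
\[
-v(y^\sharp)=w_0(y)+b\ge v^+(y)+b\quad\text{for }y\in\cC.
\]
Lemma~\ref{comparison} yields $H_{E_v}(x,v(x))<0$. This contradicts Lemma~\ref{barrier} with $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCone}]
The symmetric functions $x\mapsto k^{-1/2}u_k(k^{1/2}x)$ are at least $k^{3/4}g$ in $\cC$, by Lemma~\ref{lower}. Therefore their subgraphs converge to $\cC\times\R$ in $L^1_{\rm loc}$. These subgraphs are $s$-minimal in balls of radius $k^{1/2}$, and so $\cC$ is $s$-minimal by (F1).
\end{proof}

\section{Entire solutions}\label{sec-entire}

\subsection{Minimal sets on one side of the cone}\label{subsec-P}
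The next lemma will be applied to the set where a limit of solutions is infinite.

\begin{lem}\label{Plemma}
Let $P\subset\cC\setminus B_1$ be an invariant set of positive measure that is $s$-minimal in $\R^n$. Then $\{q>M\}\subset P$ for some $M<\infty$.
\end{lem}

\begin{proof}
We replace $P$ by its interior. Then $P$ is open and invariant, and the set $D=\bar\cC\setminus P$ is closed and invariant. In this proof constants may depend on $P$.

First we show that
\begin{equation}\label{L1}
\abs{D\cap B_R}\le CR^{n-2}\quad\text{for all }R\ge1.
\end{equation}
Fix $x_0\in P$. It is enough to consider large $R\ge2\abs{x_0}$. Let $b\ge0$ be the largest number such that
\[
q(y)\ge b\bigl(1-\abs y^2/R^2\bigr)\quad\text{for all }y\in\bar P.
\]
Then $b\le2q(x_0)$, and equality holds at some $x\in\bar P\cap\bar B_R$. Since $\abs x\ge1$, we may take $x$ to be normal. Set $\eta=-b/R^2$, so that $\abs\eta\le1/10$ for large $R$. The set $F=\{q_\eta>b\}$ contains $P$, and $x\in\p F\cap\p P$. Applying (F3) to the complements and using Lemma~\ref{quadric}, we obtain
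\[
2\int_{F\setminus P}K(x-y)\,dy\le H_F(x)\le b\,\abs x^{-s}\left(\frac C{R^2}-\frac c{\abs x^2}\right)\le C'R^{-2-s}.
\]
For the last step, note that the bracket is negative unless $\abs x$ is comparable to $R$. As $K(x-y)\ge(2R)^{-n-s}$ for $y\in B_R$, it follows that $\abs{(F\setminus P)\cap B_R}\le CR^{n-2}$. Up to a null set, $D$ is contained in $(F\setminus P)\cup\{0<q\le b\}$. Thus \eqref{L1} follows from \eqref{slab1}.

If $y\in D$ and $q(y)>0$, the ball with center $y$ and radius $q(y)/(2\abs y)$ lies in $\cC$. So (F2) and \eqref{L1} give $(q(y)/\abs y)^n\le C(1+\abs y)^{n-2}$. In particular,
\begin{equation}\label{small}
q(y)=o(\abs y^2)\quad\text{as }\abs y\to\infty,\ y\in D.
\end{equation}

Now let $0<\eta\le1/10$. By \eqref{small}, the function $q_\eta$ attains its maximum over $D$ at a point $x=x_\eta$. The maximum is positive because $\cC\cap B_1\subset D$, and we may take $x$ to be normal. The set $F=\{q_\eta>q_\eta(x)\}$ is contained in $P$, and $x\in\p F\cap\p P$. Put $\ve=q(x)/\abs x^2=q_\eta(x)/\abs x^2+\eta$. By (F3) and Lemma~\ref{quadric},
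\begin{equation}\label{inner}
2\int_{P\setminus F}K(x-y)\,dy\le-H_F(x)\le C\ve\abs x^{-s}.
\end{equation}

We claim that $q(x_\eta)$ is bounded independently of $\eta$. Suppose instead that $q(x)\to\infty$ along a sequence of these points. Then $\abs x\to\infty$, and $\ve\to0$ by \eqref{small}. Fix $\theta\in(0,1/4)$, and let
\[
S=\{y\in B_{\theta\abs x}(x)\colon0<q(y)<q(x)/2\}.
\]
For $y\in S$ we have $\abs y^2\ge\abs x^2/2$, and hence $q_\eta(y)<q_\eta(x)/2$. Thus $S$ does not meet $F$. Far along the sequence, \eqref{slab2} applies with $\ell=\theta\abs x$ and gives
\[
\abs S\ge c\,\theta^{n-1}q(x)\abs x^{n-2},
\]
where $c$ does not depend on $\theta$. On the other hand, $\abs{S\setminus P}\le C\abs x^{n-2}$ by \eqref{L1}. Since $q(x)\to\infty$, eventually $\abs{S\cap P}\ge\abs S/2$. Therefore
\[
\int_{P\setminus F}K(x-y)\,dy\ge\tfrac12\abs S\,(\theta\abs x)^{-n-s}\ge c\,\theta^{-1-s}\ve\abs x^{-s}.
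\]
For small $\theta$ this contradicts \eqref{inner}, and the claim is proved.

Consequently there is $M$ such that $q_\eta\le q(x_\eta)\le M$ in $D$ for all $\eta\in(0,1/10]$. Letting $\eta\to0$, we get $q\le M$ in $D$.
\end{proof}

\subsection{Height estimate}
We now use the barrier with $\eta>0$.

\begin{lem}\label{height}
Let $u\colon\R^n\to[-\infty,\infty]$ be symmetric, with $u\ge0$ in $\cC$ and $\abs u\le1$ in $B_1$. If $E_u$ is $s$-minimal in $\R^{n+1}$, then $u\in L^\infty_{\rm loc}(\R^n)$.
\end{lem}

\begin{proof}
The main point is that $P=\{u=+\infty\}$ is a null set. Suppose that it is not. The downward translates of $E_u$ converge to $P\times\R$, so $P$ is $s$-minimal by (F1). By Lemma~\ref{Plemma}, there is $M\ge1$ such that $u=+\infty$ a.e. in $\{q>M\}$. Below, constants may depend on $M$ but not on $\eta$.

Let $Z$ be the set of points of $\bar\cC\times[0,\infty)$ that are not interior points of $E_u$. It is closed and invariant, and $q\le M$ on $Z$. For $0<\eta\le1/10$, let
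\[
b=\sup\{20\,w_\eta(y)-\tau\colon(y,\tau)\in Z\}.
\]
The point $y_0=(e/2,e/2)$ lies in $B_1$, and therefore $(y_0,1)\in Z$. At $y_0$ we have $q_\eta\ge1/5$ and $\abs\xi^{1/2}\ge1/2$, whence $b\ge1$. At every point of $Z$ where $20\,w_\eta(y)-\tau\ge1$, we have $q_\eta(y)>0$ and so $\eta\abs y^2\le M$. These points form a compact set. Hence the supremum is attained at some $X=(x,t)\in Z$ with $q_\eta(x)>0$, and by \eqref{orbit} we may take $x=(re,ze)$ to be normal. We record that
\begin{equation}\label{touch}
\eta\abs x^2\le M,\qquad 1\le t+b=20\,w_\eta(x)\le20M\abs x^{1/2}.
\end{equation}
In particular, $\abs x\ge c$.

Set $v=20\,w_\eta-b$, so that $v(x)=t\ge0$. If $y\in\cC$ and $0\le\tau<v(y)$, then $(y,\tau)\notin Z$. Together with $u\ge0$, this shows that $v\le u$ a.e. in $\cC$. It follows also that $X\in\p E_u$. By \eqref{rot}, the function $v$ depends only on $\abs{y'}$, $\abs{y''}$, and $q(y)$, and $\abs{\xi(y^\sharp)}\ge\abs{\xi(y)}$ for $y\in\cC$. Thus
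\[
-v(y^\sharp)=20\abs{\xi(y^\sharp)}^{1/2}\bigl(q(y)+\eta\abs y^2\bigr)+b\ge v^+(y)+1\quad\text{for }y\in\cC.
\]
Lemmas~\ref{comparison} and \ref{barrier} now give
\begin{equation}\label{final}
\int_\cC\int_{v^+(y)}^{v^+(y)+1}K(x-y^\sharp,t+\tau)\,d\tau\,dy\le C\eta\abs x^{-s}.
\end{equation}

To bound the left side from below, note that $z=q(x)/r\le C/\abs x$ and $\abs x\ge c$. So we can choose $\ell=C_1\abs x^{1/2}$, with $C_1$ independent of $\eta$, such that $\ell\ge\max\{4z,1\}$. We also have $\ell\le C\abs x$. By \eqref{slab2}, the set $S=\{0<q<1\}\cap B_\ell(x)$ satisfies
\[
\abs S\ge c\,\ell^{n-1}\abs x^{-1}.
\]
Let $y\in S$. Then $\abs{y'-re}\le\ell$ and $\abs{y''}\le\ell+z$, and hence $\abs{x-y^\sharp}\le C\ell$. Moreover, $v^+(y)\le20\abs y^{1/2}\le C\ell$, and $t\le C\ell$ by \eqref{touch}. Therefore the left side of \eqref{final} is at least
\[
c\,\abs S\,\ell^{-n-1-s}\ge c\,\abs x^{-1}\ell^{-2-s}\ge c\,\abs x^{-2-s/2}.
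\]
We arrive at
\[
\abs x^{s/2}\le C\eta\abs x^2.
\]
By \eqref{touch}, the right side is at most $CM$. So $c\le\abs x\le C$, and the same inequality then shows that $\eta\ge c$. This is false for small $\eta$, and thus $\abs P=0$.

Finally, suppose that $u$ is not essentially bounded from above in some ball $B_R$. Then for every $T$ there is a point $X\in\bar B_R\times(T+1,\infty)$ that is not an interior point of $E_u^c$. Applying (F2) in $B_1(X)$, we get $\abs{\{u>T\}\cap B_{R+1}}\ge c$ with $c$ independent of $T$. This contradicts $\abs P=0$. The lower bound follows because $u$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}
By (F5), each $u_k$ is smooth near the origin. It is symmetric, and so $u_k(0)=0$ and $u_k(-x)=u_k(x)$. Hence $\nabla u_k(0)=0$, and the continuous function
\[
R\mapsto R^{-1}\max_{\bar B_R}u_k,\qquad0<R\le2,
\]
tends to $0$ as $R\to0$. By Lemma~\ref{lower}, its value at $R=2$ is at least $g(\sqrt2e,\sqrt2e)/2=2^{1/4}>1$. Thus it takes the value $1$ at some $R_k\in(0,2)$. The functions
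\[
\tilde u_k(x)=R_k^{-1}u_k(R_kx)
\]
are symmetric and non-negative in $\cC$, and they satisfy
\[
\max_{\bar B_1}\abs{\tilde u_k}=\max_{\bar B_1}\tilde u_k=1.
\]
Their subgraphs are $s$-minimal in balls of radius $k/2$.

By (F1), a subsequence of these subgraphs converges in $L^1_{\rm loc}$ to a set that is $s$-minimal in $\R^{n+1}$. Then $\arctan\tilde u_k$ converges in $L^1_{\rm loc}(\R^n)$ along this subsequence, and almost everywhere along a further one. Let $u\colon\R^n\to[-\infty,\infty]$ be the limit of $\tilde u_k$ where it exists, and let $u=0$ elsewhere. The limit set is $E_u$, and $u$ satisfies the assumptions of Lemma~\ref{height}. Hence $u\in L^\infty_{\rm loc}(\R^n)$. After a change on a null set, (F5) shows that $u\in C^\infty(\R^n)$. By continuity, $u$ is still symmetric and non-negative in $\cC$.

It remains to check that $u$ is not affine. Choose $x_k\in\bar B_1$ with $\tilde u_k(x_k)=1$. Applying (F2) in the ball with center $(x_k,1)$ and radius $1/2$, we obtain
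\[
\abs{E_{\tilde u_k}\cap\bigl(B_2\times(1/2,3/2)\bigr)}\ge c.
\]
This inequality passes to the limit, and so $u\not\equiv0$. An affine symmetric function is even and vanishes at the origin, so it is identically zero. Therefore $u$ is not affine. \qed

\end{document}
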